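\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[bookmarks=false]{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\EL}{\operatorname{EL}}
\newcommand{\GL}{\operatorname{GL}}
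\newcommand{\St}{\operatorname{St}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\pf}{\noindent{\it Proof.} }
\newcommand{\epf}{\hfill$\blacksquare$\medskip}

\begin{document}

\title[II$_1$ factors with mutually non-embeddable ultrapowers]{II$_1$ factors with mutually non-embeddable ultrapowers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct icc property (T) groups $\Gamma_S$, indexed by the subsets $S$ of $\N$, such that $L(\Gamma_S)$ embeds into an ultrapower of $L(\Gamma_T)$ if and only if $S\subset T$. In particular, there is a continuum of property (T) II$_1$ factors none of which embeds into an ultrapower of another. It follows that II$_1$ factors have continuum many universal theories, which answers a question of Goldbring.
\end{abstract}

\maketitle

\section{Introduction}

An ultrapower retains only part of the structure of a II$_1$ factor, and for a long time few separable factors could be told apart by their ultrapowers. This changed when Boutonnet, Chifan and Ioana \cite{BCI17} showed that the continuum of factors built by McDuff \cite{MD69} have pairwise non-isomorphic ultrapowers. In the language of continuous model theory, these factors are pairwise not elementarily equivalent. The invariants of \cite{BCI17} come from central sequences. For full factors, two elementary equivalence classes were exhibited in \cite{CIKE23}, and Peterson \cite{Pe26} then obtained a continuum of classes by using free products. Very recently, matrix ultraproducts were also shown to have continuum many theories \cite{AG26,AT26}.

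All these results concern isomorphisms. A coarser comparison asks whether $M$ \emph{embeds} into an ultrapower of $N$. This holds exactly when every universal sentence has at most the same value in $M$ as in $N$ (see \cite{FHS14}). Thus two factors have the same \emph{universal theory} if and only if each embeds into an ultrapower of the other. Connes' embedding problem asked whether all II$_1$ factors have the same universal theory as the hyperfinite factor $\cR$.

The negative solution of that problem in \cite{JNVWY20} gave a second universal theory. Goldbring and Hart \cite{GH24} deduced from \cite{JNVWY20} that there is an infinite descending sequence of universal theories. More recently, Alekseev, Liu and Thom \cite{ALT26} found a group factor which does not embed into an ultrapower of $\cR$. Goldbring asked whether there are continuum many universal theories of II$_1$ factors \cite[Question 3.13]{Go22}. To our knowledge, only countably many have been exhibited so far.

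We answer this question by showing that embeddability into ultrapowers realizes the whole partially ordered set of subsets of $\N$, already among property (T) group factors.

\subsection{Construction and statement of the result}\label{construction}

All rings below are unital algebras over the field $\F_2$ with two elements. For a ring $B$, let $\EL_k(B)$ be the group generated by the elementary $k\times k$ matrices over $B$, and put $\EL_\infty(B)=\bigcup_k\EL_k(B)$.

Our examples are built from a sequence $(R_i)_{i\in\N}$ of $3$-generated rings, which is provided by Theorem \ref{independent}. For $S\subset\N$, consider the countable ring
\[B_S=\F_2 1+\bigoplus_{i\in S}R_i\;\subset\;\prod_{i\in\N}R_i.\]
Enumerate $B_S=\{b_0,b_1,\dots\}$, allowing repetitions. Inside the ring of $\Z\times\Z$ band matrices over $B_S$, let $\widetilde B_S$ be the subring generated by
\begin{itemize}
\item the bilateral shift and its inverse,
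\item the matrix unit $E_{00}$, and
\item the diagonal matrix $f$ with entry $b_k$ at position $2^k$, for $k\geq0$, and $0$ elsewhere.
\end{itemize}

\begin{definition}
For $S\subset\N$ we put $\Gamma_S=\EL_3(\widetilde B_S)$ and $M_S=L(\Gamma_S)$.
\end{definition}

\begin{theorem}\label{main}
Each $\Gamma_S$ is an icc group with property (T). For $S,T\subset\N$ and a free ultrafilter $\omega$ on $\N$, the following are equivalent:
\begin{enumerate}
\item $S\subset T$.
\item $M_S$ embeds into $M_T^\omega$.
\item $M_S$ embeds into an ultraproduct, along some ultrafilter on some set, of amplifications of the infinite tensor power $M_T^{\bar\otimes\infty}$.
\end{enumerate}
The same equivalence holds for the McDuff factors $N_S=L(\EL_\infty(B_S))$.
\end{theorem}

\begin{corollary}\label{maincor}
If $S\neq T$, then $M_S^\cU$ is not isomorphic to any amplification of $M_T^\cV$, for any ultrafilters $\cU$ and $\cV$. Moreover, there is a continuum of property (T) group factors none of which embeds into an ultrapower of another. In particular, II$_1$ factors have continuum many universal theories.
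\end{corollary}

The proof of Theorem \ref{main} has two parts.
\begin{itemize}
\item In Section \ref{sectionfinite} we show that a good enough matrix model of $\EL_\ell(R)$, for a fixed large $\ell$, yields an honest finite quotient of any prescribed finite set of relations of the ring $R$. The accuracy required of the model can be computed from those relations. See Theorem \ref{detect}.
\item In Section \ref{sectionindependent} we use this computable bound in a diagonal argument. It produces rings $R_i$ such that each has a finite configuration of unitaries which cannot be approximated using all the others together. See Theorem \ref{independent}.
\end{itemize}

The first part has a consequence of independent interest. A ring is \emph{LEF} if each finite subset admits an injective map into a finite ring which preserves $1$ and all sums and products that stay in the subset. A group is \emph{hyperlinear} if its von Neumann algebra embeds into a matrix ultraproduct.

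\begin{corollary}\label{lef}
Let $R$ be a countable $\F_2$-algebra. Then $\EL_\infty(R)$ is hyperlinear if and only if $R$ is LEF.
\end{corollary}

Our main external input is the theorem of Alekseev, Liu and Thom on commutants of Kazhdan groups, from the recent preprint \cite{ALT26}. It is recalled as Theorem \ref{ALT}. We also use property (T) for elementary groups \cite{EJ10} and finite presentability of Steinberg groups \cite{KM99}. We do not use $\mathrm{MIP}^*=\mathrm{RE}$.

Several ideas are borrowed. Extracting an exact finite object from clusters of approximate solutions is due to Kun and Thom \cite{KT19}, who did so for almost automorphisms of sofic approximations. Our clusters come instead from the linearity test of Blum, Luby and Rubinfeld \cite{BLR93}, in the Fourier analytic form of \cite{BCHKS96}. The block triangular groups of Section \ref{elementary} resemble those in \cite{Th10}. The encoding of counter machines follows the tradition of \cite{Sl81,KMS17}. The diagonal argument is modelled on Mostowski's independent formulas \cite{Mo61}, and self-reference is also central to \cite{JNVWY20}. The sparse matrix $f$ is a version of the embedding trick of \cite{NN59}.

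\section{Preliminaries}

\subsection{Terminology}
A tracial von Neumann algebra $(M,\tau)$ carries the norm $\|x\|_2=\tau(x^*x)^{1/2}$. Embeddings are unital and trace preserving. A \emph{symmetry} is a self-adjoint unitary. A \emph{matrix ultraproduct} is a tracial ultraproduct $\prod_\omega M_{k_m}(\C)$, where $\omega$ is a free ultrafilter on $\N$. Unitaries in an ultraproduct lift to unitaries, and symmetries lift to symmetries.

A countable group $\Gamma$ \emph{locally embeds} into a group $\Lambda$ if each finite subset of $\Gamma$ has an injective map to $\Lambda$ preserving the products that stay in the subset. Then $\Gamma$ embeds into the algebraic ultrapower of $\Lambda$, so $L(\Gamma)$ embeds into $L(\Lambda)^\omega$. For the same reason, a countable group which embeds into an algebraic ultraproduct of finite groups is hyperlinear. This applies to increasing unions of residually finite groups.

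We write $\cF=\F_2\langle t_1,t_2,t_3\rangle$ for the free algebra on three generators.

\subsection{Tests and ultraproducts}

\begin{definition}
A \emph{test} is a triple $\ft=(E,z,\delta)$, where $E$ is a finite subset of a free group $\Pi$ of finite rank, $z\in\Pi$, and $\delta>0$ is rational. A tracial von Neumann algebra $M$ \emph{passes} $\ft$ if there is a homomorphism $\pi$ from $\Pi$ to the unitary group of $M$ such that
\[\sum_{r\in E}\|\pi(r)-1\|_2^2<\delta\quad\text{and}\quad\re\tau(\pi(z))<\tfrac14.\]
\end{definition}

\begin{lemma}\label{tests}
The algebras which do not pass a given test form a class closed under subalgebras and ultraproducts. Moreover, there is an algorithm which, given a test $\ft$ and a solution of the word problem in a countable group $\Lambda$, halts if and only if $L(\Lambda)$ passes $\ft$.
\end{lemma}

\pf The first assertion holds because unitaries lift and the inequalities are strict. For the second, the unitaries $\exp(ih)$, with $h=h^*\in\mathbb Q(i)[\Lambda]$, are $\|\cdot\|_2$-dense in the unitary group of $L(\Lambda)$ by Kaplansky's theorem. The trace of a word in such unitaries can be computed to any precision from the exponential series. So we may search through all tuples of them. \epf

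\begin{theorem}[{\cite[Theorem B]{ALT26}}]\label{ALT}
Let $K$ be a group with property (T), and let $\pi$ be a homomorphism from $K$ to the unitary group of $\cM=\prod_\omega M_{k_m}(\C)$. Then there are unital $*$-subalgebras $Q_m\subset M_{k_m}(\C)$ such that $\pi(K)'\cap\cM=\prod_\omega Q_m$.
\end{theorem}

In this situation the center of $\pi(K)'\cap\cM$ is the ultraproduct of the centers of the $Q_m$. Indeed, averaging over the unitary group of $Q_m$ shows that the $\|\cdot\|_2$-distance from $x\in Q_m$ to the center is at most $\sup_u\|[u,x]\|_2$, where $u$ runs over that group.

\subsection{Elementary groups}\label{elementary}
We write $e_{ij}(a)$ for the elementary matrix with entry $a$ at position $(i,j)$. Recall that $[e_{ik}(a),e_{kj}(b)]=e_{ij}(ab)$ for distinct $i,j,k$. We need the following two results.
\begin{itemize}
\item Let $R$ be a ring generated by $a_0=1,a_1,\dots,a_d$, and let $n\geq3$. Then $\EL_n(R)$ has property (T). Its Kazhdan constant with respect to the elements $e_{ij}(a_k)$ is at least $c/\sqrt{n+d}$, with $c>0$ absolute \cite[Theorem 1.1 and Section 6]{EJ10}.
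\item If $R$ is a finitely presented ring, then the Steinberg group $\St_4(R)$ is finitely presented \cite[Theorem 3]{KM99}.
\end{itemize}

Put $A=M_4(\cF)$, and fix a finite set $A_0\ni1$ of generators of this ring. For $n\geq4$, let $N=n+4$ and consider the subgroup
\[P=\left\{\begin{pmatrix}g&*&*\\0&h&*\\0&0&1\end{pmatrix}\;:\;g\in\EL_n(A),\ h\in\EL_3(A)\right\}<\EL_N(A).\]
We will use the following subgroups of $P$:
\begin{itemize}
\item $G=\EL_n(A)$, placed in the upper left corner;
\item the normal subgroup $H$ defined by $g=1$, so that $P=HG$;
\item the group $G_1<G$ generated by the $e_{ij}(a)$ with $i,j\leq n$ and $j\neq1$;
\item the finite group $\Sigma=\GL_n(\F_2)<G$.
\end{itemize}
The matrices $\prod_{i\leq n}e_{iN}(a_i)$ are central in $H$, and $G$ acts on them by conjugation as it does on column vectors. For $K\in\{G,G_1,H,P\}$, let $X_K$ be the set of those $e_{ij}(a)$, $a\in A_0$, which lie in $K$.

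\begin{lemma}\label{kazhdan}
Each $K\in\{G,G_1,H,P\}$ is generated by $X_K$ and has property (T). There is a constant $C$, independent of $n$, with the following property. If $K\in\{G,G_1\}$ and $\xi$ is a vector in a unitary representation of $K$, then the projection $\xi^K$ of $\xi$ onto the invariant vectors satisfies
\begin{equation}\label{gap}
\|\xi-\xi^K\|\leq Cn^2\max_{s\in X_K}\|s\xi-\xi\|.
\end{equation}
\end{lemma}

\pf For $G$ this is the result of \cite{EJ10} stated above. Let $G_2\cong\EL_{n-1}(A)$ be the elementary group on the indices $2,\dots,n$. Every element of $G_1$ is an element of $G_2$ times a product $\prod_{j=2}^ne_{1j}(a_j)$. Also $e_{1j}(a)=[e_{1k}(1),e_{kj}(a)]$ for $k\in\{2,\dots,n\}\setminus\{j\}$. So every element of $G_1$ is a product of at most $4n$ elements of $G_2\cup X_{G_1}$. By the Kazhdan bound for $G_2$, it moves $\xi$ by at most $O(n^{3/2})\max_{s\in X_{G_1}}\|s\xi-\xi\|$. Since $\xi^{G_1}$ lies in the closed convex hull of the orbit of $\xi$, we get \eqref{gap}.

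In the same way, every element of $H$ is a product of boundedly many elements from $X_H$ and from the middle copy of $\EL_3(A)$. Hence $H$ has property (T), and so does $P=HG$. \epf

\section{Finite quotients from matrix models}\label{sectionfinite}

This section is devoted to the following theorem.

\begin{theorem}\label{detect}
There are an integer $\ell$ and an algorithm which assigns to each finite set $\Phi\subset\cF$ and each $w\in\cF$ a test $\ft(\Phi,w)$, such that:
\begin{enumerate}
\item If $R$ is a quotient of $\cF$ in which $\Phi$ vanishes and $w$ does not, then $L(\EL_\ell(R))$ passes $\ft(\Phi,w)$.
\item If some matrix algebra passes $\ft(\Phi,w)$, then $\cF$ has a finite quotient in which $\Phi$ vanishes and $w$ does not.
\end{enumerate}
\end{theorem}

The finite quotient will come from an action of $\St_4(\cF)$ on a finite set of clusters of symmetries. We first describe these symmetries.

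\subsection{Almost linear symmetries}
Let $G$ act by trace preserving automorphisms on an abelian tracial von Neumann algebra $D$. Write $D^{G_1}$ for the algebra of $G_1$-fixed elements. Put $W=\F_2^n$, with basis $\be_1,\dots,\be_n$, and $W_j=\{b\in W:b_j=0\}$.

The stabilizer of $\be_1$ in $\Sigma$ is contained in $G_1$. So for a symmetry $u\in D^{G_1}$ we may define $u_0=1$ and $u_{g\be_1}=g\cdot u$ for $g\in\Sigma$. We measure the linearity of $b\mapsto u_b$ by
\[\beta(u)=\tau(u_{\be_1}u_{\be_2}u_{\be_1+\be_2}).\]

We record two facts. The first is that
\begin{equation}\label{fixed}
e_{ij}(a)\cdot u_b=u_b\quad\text{for all $a\in A$, $b\in W_j$, and distinct $i,j\leq n$.}
\end{equation}
Indeed, suppose $b\neq0$, and choose $g\in\Sigma$ with $g\be_1=b$ whose $j$-th row is $\be_2^{\,t}$. Then $g^{-1}e_{ij}(a)g$ is a product of matrices $e_{k2}(a)$, so it lies in $G_1$.

The second fact concerns an arbitrary symmetry $u\in D$. Let $u^\sharp\in D^{G_1}$ be the sign of $E_{D^{G_1}}(u)$, where $\operatorname{sign}(0)=1$. Then $|u^\sharp-E_{D^{G_1}}(u)|\leq|u-E_{D^{G_1}}(u)|$, so \eqref{gap} gives
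\begin{equation}\label{round}
\|u-u^\sharp\|_2\leq2Cn^2\max_{s\in X_{G_1}}\|s\cdot u-u\|_2.
\end{equation}

\begin{lemma}\label{linear}
Put $\eps=10^{-4}$. The following holds for all sufficiently large $n$. Assume that $G$ acts ergodically on $D$, and let $u,u'\in D^{G_1}$ be symmetries with $\beta(u),\beta(u')\geq1-\eps$. Then:
\begin{enumerate}
\item There is a symmetry $v\in D^{G_1}$ with $\beta(v)\geq1-\eps/4$ and $\|u-v\|_2\leq1/30$.
\item Either $\|u-u'\|_2\leq1/20$ or $\|u-u'\|_2\geq7/5$.
\end{enumerate}
\end{lemma}

\pf Passing to a separable invariant subalgebra, we may assume that $D=L^\infty(\Omega,\mu)$ and that the action comes from a measure preserving action on $\Omega$. All implied constants below are independent of $n$ and of the action.

For $b,c\in W$, let $F(b,c)$ denote either $u_bu_cu_{b+c}$ or $u_bu'_b$. Let $\bar F$ be the average of $F$ over $W\times W$. We claim that
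\begin{equation}\label{concentration}
\|\bar F-\tau(F(\be_1,\be_2))\|_2=O(n^22^{-n/2}).
\end{equation}
Let $\bar F_j$ be the average over $W_j\times W_j$. By $\Sigma$-equivariance, $\tau(F(b,c)F(b',c'))$ takes the same value on all linearly independent quadruples $(b,c,b',c')$. Four independent random vectors, each uniform in $W$ or in $W_j$, are linearly dependent with probability $O(2^{-n})$. Expanding the square therefore gives $\|\bar F-\bar F_j\|_2^2=O(2^{-n})$. By \eqref{fixed}, $e_{ij}(a)$ fixes $\bar F_j$. So every $s\in X_G$ moves $\bar F$ by $O(2^{-n/2})$. Ergodicity and \eqref{gap} now yield $\|\bar F-\tau(\bar F)\|_2=O(n^22^{-n/2})$. Since $\tau(\bar F)=\tau(F(\be_1,\be_2))+O(2^{-n})$, the claim follows.

For $x\in\Omega$, define $f_x:W\to\{\pm1\}$ by $f_x(b)=u_b(x)$. Fourier expansion on $W$ and Parseval's identity give
\[\mathbb E_{b,c}\,f_x(b)f_x(c)f_x(b+c)=\sum_\chi\widehat f_x(\chi)^3\leq\max_\chi\widehat f_x(\chi).\]
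Call $x$ \emph{good for $u$} if this maximum is at least $1-2\eps$. Then $f_x$ agrees with a unique character $\chi_x$ outside a proportion at most $\eps$ of $W$. For the other points put $\chi_x=1$. The good points form a $\Sigma$-invariant set. By \eqref{concentration}, its complement has measure $O(n^42^{-n})$.

(1) Define symmetries $y_b\in D$ by $y_b(x)=\chi_x(b)$. Then $y_by_c=y_{b+c}$, and $g\cdot y_b=y_{gb}$ for $g\in\Sigma$. In particular, $\tau(u_by_b)$ does not depend on $b\neq0$. Its average over $W$ is $\int\widehat f_x(\chi_x)\,d\mu(x)\geq1-2\eps-o(1)$. Hence $\|u-y_{\be_1}\|_2^2\leq6\eps$ for large $n$.

Let $s=e_{ij}(a)\in X_{G_1}$, so that $j\neq1$ and $\be_1\in W_j$. By \eqref{fixed}, $f_x$ and $f_{s^{-1}x}$ coincide on $W_j$. If $x$ and $s^{-1}x$ are both good, then $\chi_x$ and $\chi_{s^{-1}x}$ agree on a proportion at least $1-4\eps>1/2$ of $W_j$. Being characters, they agree on all of $W_j$, and in particular at $\be_1$. Thus $\|s\cdot y_{\be_1}-y_{\be_1}\|_2=O(n^22^{-n/2})$.

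By \eqref{round}, the symmetry $v=(y_{\be_1})^\sharp$ satisfies $\|v-y_{\be_1}\|_2=O(n^42^{-n/2})$. Since $b\mapsto y_b$ is multiplicative and equivariant, $\beta(v)\geq1-3\|v-y_{\be_1}\|_2$. As $\sqrt{6\eps}<1/30$, this proves (1) for large $n$.

(2) By \eqref{concentration}, for large $n$ there is a point $x$, good for both $u$ and $u'$, such that $\mathbb E_b\,u_b(x)u'_b(x)$ is within $\eps$ of $\tau(uu')$. The function $b\mapsto u_b(x)u'_b(x)$ agrees with a character outside a proportion at most $2\eps$ of $W$. So its mean is within $4\eps$ of $0$ or of $1$. Therefore $\|u-u'\|_2^2=2-2\tau(uu')$ is at most $10\eps$ or at least $2-10\eps$. \epf

From now on we fix an even $n$ for which Lemma \ref{linear} holds, and we put $\ell=4N$. By Lemma \ref{kazhdan}, we can fix an integer $C_0$ such that, for $K\in\{G_1,H,P\}$, any $g\in K$, and any vector $\xi$ in a unitary representation of $K$,
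\begin{equation}\label{gap2}
\max\big\{\|\xi-\xi^K\|^2,\ \|g\xi-\xi\|^2\big\}\leq C_0\sum_{s\in X_K}\|s\xi-\xi\|^2.
\end{equation}

\subsection{Construction of the tests}
Let $\Pi$ be the free group on $X_P$ and let $q:\Pi\to P$ be the quotient map. Membership in $\ker q$ is decidable, since $P$ is a group of matrices over $\cF$.

The group $\St_4(\cF)$ is generated by the finite set $Z$ of all $x_{ij}(t)$ with $t\in\{1,t_1,t_2,t_3\}$. Let $\Delta$ be the free group on $Z$, and let $\Delta_m$ be its ball of radius $m$. Fix a finite set $\Psi_0\subset\Delta$ of defining relators for $\St_4(\cF)$. Using the Steinberg relations, we can compute for each $r\in\cF$ a word $\langle r\rangle\in\Delta$ representing $x_{12}(r)$.

For $v\in\Delta$, let $\bar v$ be its image in $\EL_4(\cF)\subset A^\times$. If $v\in Z$, then $\bar v$ is an involution. Hence $\diag(\bar v,\bar v)=\diag(\bar v,\bar v^{-1})$ lies in $\EL_2(A)$, by Whitehead's lemma. As $n$ is even, we can fix a homomorphism $\theta:\Delta\to\Pi$ such that
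\[q(\theta(v))=\diag(\bar v,\dots,\bar v)\in G\quad\text{for all }v\in\Delta.\]
These elements commute with $\Sigma$ and normalize both $G_1$ and $H$. Define finite subsets of $\Pi$ by
\[U_m^P=\theta(\Delta_m),\qquad U_m^K=\{\theta(v)^{-1}s\theta(v):v\in\Delta_m,\ s\in X_K\}\quad\text{for }K\in\{G_1,H\}.\]
In all three cases $q(U_m^K)\subset K$. The next lemma is an effective form of \eqref{gap2} for approximate representations.

\begin{lemma}\label{effective}
Given $m\geq1$, one can compute a finite set $E_m\subset\ker q$ and a rational $0<\delta_m\leq1/m$ such that:
\begin{enumerate}
\item $E_m$ contains all elements of $\ker q$ of length at most $m$, and all commutators $[\theta(v),e_{ij}(1)]$ with $v\in\Delta_m$ and $i,j\leq n$.
\item Let $\rho$ be a unitary representation of $\Pi$, and let $\xi$ be a vector with $\|\xi\|\leq1$ and $\|\rho(r)\xi-\xi\|\leq\delta_m$ for all $r\in E_m$. Then for $K\in\{G_1,H,P\}$ and $g\in U_m^K$,
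\[\|\rho(g)\xi-\xi\|^2\leq C_0\sum_{s\in X_K}\|\rho(s)\xi-\xi\|^2+\frac1m.\]
\end{enumerate}
\end{lemma}

\pf Let $k\geq m$ exceed the lengths of the words in the sets $U_m^K$ and of the commutators in (1). Consider the real functions $\varphi$ on the ball of radius $2k$ in $\Pi$ such that
\begin{itemize}
\item the matrix $(\varphi(g^{-1}h))_{|g|,|h|\leq k}$ is symmetric and positive semidefinite,
\item $\varphi(1)\leq1$, and
\item $\psi(r)\leq k^{-2}$ for all $r\in\ker q$ with $|r|\leq k$, where $\psi=2\varphi(1)-2\varphi$.
\end{itemize}
Let $(*_k)$ be the assertion that every such function satisfies $\psi(g)\leq C_0\sum_{s\in X_K}\psi(s)+1/m$ for all $K$ and all $g\in U_m^K$. By Tarski's decision procedure for the real field, we can decide whether $(*_k)$ holds.

It holds for some $k$. Otherwise, a pointwise limit of counterexamples would be a positive definite function on $\Pi$ which is constant on the normal subgroup $\ker q$. Its GNS representation would factor through $P$ and violate \eqref{gap2}.

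Take the first $k$ for which $(*_k)$ holds, and put $E_m=\{r\in\ker q:|r|\leq k\}$ and $\delta_m=1/k$. Then (2) follows by taking $\varphi=\re\langle\rho(\cdot)\xi,\xi\rangle$. \epf

Now let $\Phi\subset\cF$ be finite and let $w\in\cF$. Let $y\in\Pi$ be the letter $e_{1N}(1)$, and put
\[\Psi=\Psi_0\cup\{\langle r\rangle:r\in\Phi\},\qquad z=y\,\theta(\langle w\rangle)\,y\,\theta(\langle w\rangle)^{-1}.\]
Note that $q(z)=e_{1N}(wE_{12})$, where $E_{12}\in A$ is a matrix unit. For every $m$ such that $\Psi\cup\{\langle w\rangle\}\subset\Delta_m$, we define
\[\ft_m(\Phi,w)=\big(E_m\cup\theta(\Psi),\ z,\ \delta_m^2/40\big).\]

\begin{proposition}\label{action}
There is an integer $m_0$, independent of $\Phi$ and $w$, with the following property. If $m\geq m_0$ and a matrix algebra passes $\ft_m(\Phi,w)$, then $\Delta$ has an action on a finite set in which $\Psi$ acts trivially and $\langle w\rangle$ does not.
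\end{proposition}

We prove this in the next subsection, after deducing the theorem from it.

\medskip
\noindent{\bf Proof of Theorem \ref{detect}.} Put $\ft(\Phi,w)=\ft_m(\Phi,w)$, for the least $m\geq m_0$ for which this test is defined. This is an algorithm, since $n,C_0,m_0,\Psi_0$ and $\theta$ are finitely many fixed data.

(1) The homomorphism $\Pi\to P\to\EL_N(M_4(R))\subset\EL_\ell(R)$ kills $E_m\cup\theta(\Psi)$ and does not kill $z$. Compose it with the regular representation.

(2) Proposition \ref{action} gives an action of $\St_4(\cF)$ on a finite set. Let $I_{ij}$ be the set of $r\in\cF$ such that $x_{ij}(r)$ acts trivially. It is an additive subgroup of finite index. The commutator relations give $I_{ij}\cF\subset I_{ik}$ and $\cF I_{ij}\subset I_{kj}$ for distinct $i,j,k$. Hence all the $I_{ij}$ are equal to a single two-sided ideal. This ideal contains $\Phi$ and does not contain $w$. \epf

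\subsection{Construction of the finite action}
Lemma \ref{linear} needs an ergodic action, which we obtain by passing to a corner. The next lemma is a variant of the expander decomposition in \cite[Theorem A]{ALT26}. We derive the form we need from Theorem \ref{ALT}.

\begin{lemma}\label{corner}
Let $\pi_m:\Pi\to U(k_m)$ be homomorphisms whose ultraproduct $\pi$ along $\omega$ factors through $P$. Then there are numbers $\eta_m\to_\omega0$ and partitions of unity $(p_{m,i})_i$ by projections in $M_{k_m}(\C)$ with the following property. The total trace of those $p=p_{m,i}$ which satisfy both conditions below tends to $1$ along $\omega$.
\begin{enumerate}
\item[(a)] $\sum_{s\in X_P}\|[\pi_m(s),p]\|_2^2\leq\eta_m\tau(p)$.
\item[(b)] $\|x\|_2^2\leq C_0\sum_{s\in X_P}\|[p\pi_m(s)p,x]\|_2^2+\eta_m\tau(p)$ for every contraction $x=pxp$ of trace zero.
\end{enumerate}
\end{lemma}

\pf By Theorem \ref{ALT}, the commutant of $\pi(P)$ has the form $\prod_\omega Q_m$. Let $(p_{m,i})_i$ be minimal projections of $Q_m$ with sum $1$. Put $\pi_m^0(s)=\sum_ip_{m,i}\pi_m(s)p_{m,i}$. This is an average of conjugates of $\pi_m(s)$ by unitaries of $Q_m$. Since $\pi(s)$ commutes with $\prod_\omega Q_m$, it follows that
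\[\sum_i\|[\pi_m(s),p_{m,i}]\|_2^2=2\|\pi_m(s)-\pi^0_m(s)\|_2^2\to_\omega0.\]

For $p=p_{m,i}$, let $a_{m,i}\geq0$ be the maximum of $\|x\|_2^2-C_0\sum_s\|[p\pi_m(s)p,x]\|_2^2$ over the contractions $x=pxp$ of trace zero. Say it is attained at $x_{m,i}$. By minimality of $p_{m,i}$, we have $E_{Q_m}(x_{m,i})=0$. So the contractions $x_m=\sum_ix_{m,i}$ define an element orthogonal to the commutant of $\pi(P)$. By \eqref{gap2},
\[\sum_ia_{m,i}=\|x_m\|_2^2-C_0\sum_{s\in X_P}\|[\pi_m^0(s),x_m]\|_2^2\to_\omega0.\]
The conclusion follows from the two displayed limits and Markov's inequality. \epf

\noindent{\bf Proof of Proposition \ref{action}.} Suppose that the conclusion fails for infinitely many $m$, and let $\omega$ be a free ultrafilter containing the set of these $m$. For each of them, choose a counterexample $(\Phi_m,w_m)$, with associated $\Psi_m$ and $z_m$. Let $\pi_m:\Pi\to U(k_m)$ witness that $\ft_m(\Phi_m,w_m)$ is passed. All limits below are along $\omega$. We will construct the required action for $\omega$-almost every $m$, which is a contradiction.

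\medskip
\noindent{\it Step 1: passing to a corner.} By Lemma \ref{effective}(1), the ultraproduct of the $\pi_m$ factors through $P$. So Lemma \ref{corner} applies. Consider the following two further conditions on $p=p_{m,i}$:
\begin{equation}\label{local}
\sum_{r\in E_m\cup\theta(\Psi_m)}\|(\pi_m(r)-1)p\|_2^2\leq\frac{\delta_m^2}4\tau(p),\qquad\re\tau(\pi_m(z_m)p)\leq\frac12\tau(p).
\end{equation}
By Markov's inequality, the first fails on projections of total trace at most $1/10$, and the second on projections of total trace at most $5/6$. Hence, for almost every $m$, some $p_m=p_{m,i}$ satisfies \eqref{local} as well as (a) and (b) of Lemma \ref{corner}.

Put $|x|_m=\|x\|_2/\tau(p_m)^{1/2}$ and $V_m(g)=p_m\pi_m(g)p_m$. Let $\cN=\prod_\omega p_mM_{k_m}(\C)p_m$, formed with the normalized traces $\tau_m$ of the corners. The sequences $g=(g_m)$ in $\Pi$ with $|[\pi_m(g_m),p_m]|_m\to0$ form a group $\cW$. The formula $V(g)=(V_m(g_m))$ defines a homomorphism from $\cW$ to the unitary group of $\cN$. Moreover, $V(g)$ commutes with $(x_m)\in\cN$ if and only if $|[\pi_m(g_m),x_m]|_m\to0$.

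By (a), $\cW$ contains the constant sequences. By \eqref{local}, the restriction of $V$ to them factors through a homomorphism $\sigma$ defined on $P$. By (b), we have $\sigma(P)'\cap\cN=\C1$.

\medskip
\noindent{\it Step 2: long words.} If $x=p_mxp_m$ is a contraction and $r\in E_m$, then \eqref{local} gives
\[|\pi_m(r)x\pi_m(r)^*-x|_m\leq2|(\pi_m(r)-1)p_m|_m\leq\delta_m.\]
So Lemma \ref{effective}(2) applies to the vector $x$ in the conjugation representation of $\Pi$ on $(M_{k_m}(\C),|\cdot|_m)$.

Let $v_m\in\Delta_m$ be any sequence. Taking $K=P$ and $x=p_m$, we see that $(\theta(v_m))\in\cW$. Write $j_m(v)=V_m(\theta(v))$, and let $j=(j_m(v_m))$, a unitary of $\cN$. Next take $K\in\{G_1,H\}$. We see that every element of $\sigma(K)'\cap\cN$ commutes with $j^*\sigma(s)j$ for all $s\in X_K$. The same holds with $j$ replaced by $j^*$. Therefore $j$ normalizes $\sigma(G_1)'\cap\cN$ and $\sigma(H)'\cap\cN$. Finally, $j$ commutes with $\sigma(\Sigma)$, by Lemma \ref{effective}(1) and \eqref{local}.

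Let $D$ be the center of $\sigma(H)'\cap\cN$. By Theorem \ref{ALT} and the remark after it, $D=\prod_\omega D_m$ for abelian unital $*$-subalgebras $D_m$ of the corners. Since $G$ normalizes $H$, it acts on $D$ by conjugation. This action is ergodic, because $P=HG$ and $\sigma(P)'\cap\cN=\C1$. Define
\[\cX=\{u\in D^{G_1}:u\text{ is a symmetry and }\beta(u)\geq1-\eps/4\}.\]
The previous paragraph shows that $j\cX j^*=\cX$ for every $j$ as above.

The element $q(y)=e_{1N}(1)$ is a central involution of $H$ which commutes with $G_1$. Hence $u^0=V(y)$ is a symmetry in $D^{G_1}$. We have $u^0_b=\sigma(\prod_{i\leq n}e_{iN}(b_i))$ for $b\in W$, so $\beta(u^0)=1$ and $u^0\in\cX$. For $v_m=\langle w_m\rangle$, the second inequality in \eqref{local} reads $\re\tau(u^0ju^0j^*)\leq1/2$. Thus
\begin{equation}\label{moved}
\|ju^0j^*-u^0\|_2\geq1\quad\text{for }j=(j_m(\langle w_m\rangle)).
\end{equation}

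\medskip
\noindent{\it Step 3: clusters.} Fix words $g,h\in\Pi$ representing elements of $\Sigma$ which send $\be_1$ to $\be_2$ and to $\be_1+\be_2$, respectively. Let $Y_m$ be the set of symmetries $u\in D_m$ such that
\[\max_{s\in X_{G_1}}|[V_m(s),u]|_m\leq\frac{\eps}{12Cn^2}\]
and
\[\re\tau_m\big(u\cdot V_m(g)uV_m(g)^*\cdot V_m(h)uV_m(h)^*\big)\geq1-\frac\eps2.\]
Let $Y\subset D$ consist of the elements represented by sequences $(u_m)$ with $u_m\in Y_m$ for almost every $m$. Lifting symmetries shows that $\cX\subset Y$.

Conversely, let $u\in Y$. By \eqref{round}, $\|u-u^\sharp\|_2\leq\eps/6$, and hence $\beta(u^\sharp)\geq1-\eps$. By Lemma \ref{linear}(1), $u$ lies within $1/20$ of an element of $\cX$. It follows that $juj^*$ lies within $1/20$ of an element of $\cX\subset Y$, for every $j$ as in Step 2. Lemma \ref{linear}(2) also shows that the distance between two elements of $Y$ is at most $3/20$ or at least $13/10$.

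We deduce that the following statements hold for almost every $m$.
\begin{enumerate}
\item[(i)] If $u,u'\in Y_m$, then $|u-u'|_m<1/5$ or $|u-u'|_m>1$.
\item[(ii)] If $v\in\Delta_m$ and $u\in Y_m$, there is $u'\in Y_m$ with $|j_m(v)uj_m(v)^*-u'|_m<1/10$.
\item[(iii)] If $v,v',vv'\in\Delta_m$, then $|j_m(vv')-j_m(v)j_m(v')|_m<1/10$.
\item[(iv)] If $v\in\Psi_m\cup\{1\}$, then $|j_m(v)-p_m|_m<1/10$.
\item[(v)] There is $u\in Y_m$ with $|j_m(\langle w_m\rangle)uj_m(\langle w_m\rangle)^*-u|_m>1/2$.
\end{enumerate}
Indeed, a sequence of counterexamples to (i) or (ii) would contradict the previous paragraph. A sequence of counterexamples to (iii) would contradict the multiplicativity of $V$ on $\cW$. Statement (iv) follows from \eqref{local}, and (v) from \eqref{moved}.

Fix such an $m$. By (i), being at distance at most $1$ is an equivalence relation on $Y_m$. It has finitely many classes, since $Y_m$ is a bounded subset of a finite dimensional space. For $v\in\Delta_m$, define a map $\alpha_v$ on the classes by $\alpha_v[u]=[u']$, with $u'$ as in (ii). Different choices of $u$ in its class and of $u'$ give results at distance less than $2/5$, so $\alpha_v$ is well defined.

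If $v,v',vv'\in\Delta_m$, then by (ii) and (iii) the classes $\alpha_{vv'}[u]$ and $\alpha_v\alpha_{v'}[u]$ have representatives at distance less than $1/2$. Hence $\alpha_{vv'}=\alpha_v\alpha_{v'}$. By (iv), $\alpha_v$ is the identity for $v\in\Psi_m\cup\{1\}$. So the maps $\alpha_v$, $v\in Z$, are permutations. They define an action of $\Delta$ in which each $v\in\Delta_m$ acts as $\alpha_v$. In this action $\Psi_m$ acts trivially. By (v), and since $1/10+1/5<1/2$, the word $\langle w_m\rangle$ acts non-trivially. This is the desired contradiction. \epf

\section{An independent sequence of rings}\label{sectionindependent}

\subsection{Independence and proof of the main results}
Given rings $(R_i)_{i\in\N}$ and $S\subset\N$, define $B_S$ as in Section \ref{construction} and put $\Lambda_S=\EL_\infty(B_S)$. Note that $\Lambda_S\subset\Lambda_T$ when $S\subset T$. Also, $e_{jk}(r)\mapsto e_{jk}(r)$ embeds $\EL_\ell(R_i)$ into $\Lambda_S$ when $i\in S$.

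\begin{theorem}\label{independent}
There are quotients $R_i$ of $\cF$ and tests $\ft_i$, $i\in\N$, such that for every $i$ the algebra $L(\EL_\ell(R_i))$ passes $\ft_i$ and the algebra $L(\Lambda_{\N\setminus\{i\}})$ does not.
\end{theorem}

To obtain Theorem \ref{main} from this, we compare $\Gamma_S$ with $\Lambda_S$.

\begin{lemma}\label{hull}
The group $\Gamma_S$ contains a copy of $\Lambda_S$ and locally embeds into $\Lambda_S$. Both groups are icc, and $\Gamma_S$ has property (T).
\end{lemma}

\pf The ring $\widetilde B_S$ is finitely generated, so $\Gamma_S$ has property (T) by \cite{EJ10}. This ring contains all matrix units $E_{xy}$, and hence all the elements $b_kE_{xy}=E_{x,2^k}fE_{2^k,y}$. View $\Gamma_S$ as a group of matrices over $B_S$ indexed by $\{1,2,3\}\times\Z$. It contains the elementary matrices joining two different copies of $\Z$. Taking commutators, it contains all elementary matrices. These generate a copy of $\Lambda_S$.

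Suppose that $g\in\Gamma_S$ has a finite conjugacy class under this copy of $\Lambda_S$. The subgroup $\EL_\infty(\F_2)$ is infinite and simple, so it centralizes $g$. Hence $g=b1$ for some $b\in B_S$. The entries of an element of $\widetilde B_S$ at sufficiently negative positions lie in $\F_2$. So $b=1$, and both groups are icc.

For the local embedding, let $I_m=\{-2^m,\dots,3\cdot2^m-1\}$, ordered cyclically. Define four matrices in $M_{I_m}(B_S)$: the cyclic shift, its inverse, and the restrictions of $E_{00}$ and $f$. Label each position by the corresponding diagonal entries of $E_{00}$ and $f$.

Let $F$ be a noncommutative polynomial over $\F_2$ of degree at most $k$ in four variables, and assume $2^m>4k$. Whether we evaluate $F$ over $\Z$ or over $I_m$, the column at $x$ is determined, up to translation, by the labels in the window of radius $k$ around $x$. A window of $I_m$ is either a window of $\Z$, or it crosses the endpoints and has only zero labels. The latter pattern also occurs in $\Z$. Conversely, each window of $\Z$ occurs in $I_m$ for all large $m$. Thus $F$ vanishes in $\widetilde B_S$ if and only if it vanishes in $M_{I_m}(B_S)$ for $\omega$-almost every $m$.

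So $\widetilde B_S$ embeds into the algebraic ultraproduct of the rings $M_{I_m}(B_S)$. Consequently, $\Gamma_S$ embeds into the algebraic ultraproduct of the groups $\EL_3(M_{I_m}(B_S))\subset\Lambda_S$. \epf

\noindent{\bf Proof of Theorem \ref{main}.} The first assertion is part of Lemma \ref{hull}. If $S\subset T$, then $\Gamma_S$ locally embeds into $\Lambda_S\subset\Lambda_T\subset\Gamma_T$. So (1) implies (2). Clearly (2) implies (3).

Now suppose that $i\in S\setminus T$. Since $\EL_\ell(R_i)\subset\Lambda_S\subset\Gamma_S$, the factor $M_S$ passes $\ft_i$. On the other hand, the group $\big(\bigoplus_\N\Gamma_T\big)\times\EL_\infty(\F_2)$ locally embeds into $\bigoplus_\N\Lambda_T$. The latter embeds block diagonally into $\Lambda_T\subset\Lambda_{\N\setminus\{i\}}$. Put $Q=M_T^{\bar\otimes\infty}$. Since $L(\EL_\infty(\F_2))\cong\cR$, Lemma \ref{tests} shows that $Q\bar\otimes\cR$ does not pass $\ft_i$. Every amplification $Q^t$ embeds into $Q^t\bar\otimes\cR^{1/t}\cong Q\bar\otimes\cR$. By Lemma \ref{tests} again, no ultraproduct of amplifications of $Q$ passes $\ft_i$. So (3) implies (1).

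The same argument applies to $N_S=L(\Lambda_S)\subset M_S$, and here $S\subset T$ even gives $N_S\subset N_T$. The factor $N_S$ is McDuff, because $e_{k,k+1}(1)$ and $e_{k+1,k}(1)$ define central sequences which do not asymptotically commute. \epf

\noindent{\bf Proof of Corollary \ref{maincor}.} If $S\neq T$, we may assume by symmetry that $S\not\subset T$. An amplification of $M_T^\cV$ is an ultrapower of an amplification of $M_T$. By Theorem \ref{main}, it cannot contain $M_S$. For the remaining assertions, note that the sets $\{2k:k\in J\}\cup\{2k+1:k\notin J\}$, for $J\subset\N$, are pairwise incomparable. \epf

We will twice use the following observation. Let a ring $R'$ be generated by $y_1,\dots,y_d$, with $d\geq2$. Then $M_d(R')$ is generated by the cyclic permutation matrix, $E_{11}$, and $\diag(y_1,\dots,y_d)$. So it is a quotient of $\cF$. Moreover, one can write down polynomials $\tilde y_l\in\cF$, depending only on $d$ and $l$, which map to the scalar matrices $y_l1$.

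\medskip
\noindent{\bf Proof of Corollary \ref{lef}.} If $R$ is LEF, then $\EL_\infty(R)$ embeds into an algebraic ultraproduct of finite groups, and hence is hyperlinear. Conversely, assume that $\EL_\infty(R)$ is hyperlinear. Let $R'\subset R$ be a finitely generated subring, and write $M_d(R')=\cF/I$. Then $\EL_\ell(\cF/I)$ is hyperlinear. By Theorem \ref{detect} and Lemma \ref{tests}, for any finite $\Phi\subset I$ and any $w\notin I$, there is a finite quotient of $\cF$ which kills $\Phi$ but not $w$. Taking products over finitely many $w$ shows that $\cF/I$ is LEF. Hence $R'$ is LEF, and so is $R$. \epf

It remains to prove Theorem \ref{independent}.

\subsection{Rings associated with machines}
We fix a standard numbering of Turing machines, all run on the empty input.

\begin{proposition}\label{machines}
Given a machine $e$, one can compute a decision procedure for an ideal $I_e\subset\cF$, a finite set $\Phi_e\subset I_e$, and an element $w_e\in\cF\setminus I_e$, such that:
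\begin{enumerate}
\item If $e$ halts, then $\cF/I_e$ is residually finite.
\item If $e$ does not halt, then $w_e$ vanishes in every finite quotient of $\cF$ in which $\Phi_e$ vanishes.
\end{enumerate}
\end{proposition}

\pf A \emph{counter machine} has a finite set of states and counters $v_1,\dots,v_k\in\N=\{0,1,\dots\}$. Each non-halting state has either one transition, which increments some $v_l$, or two transitions: one decrements $v_l$ if $v_l>0$, and the other is taken if $v_l=0$.

From $e$ we can compute a counter machine with the following two properties. If $e$ halts, then all its runs are finite, whatever the starting state and counter values. If $e$ does not halt, then the run from the initial state $0$ with zero counters is infinite.

Indeed, the predicate ``$e$ halts within $x$ steps'' is primitive recursive, uniformly in $e$. So it is computed by a program using only bounded loops \cite{MR67}. Compile this program so that each loop decrements its own counter, which the body of the loop does not modify. By induction on the nesting depth, the resulting block reaches its exit from any state and any counter values. Our machine repeats the following pass: clear all counters except $x$, run the block on a copy of $x$, stop if the answer is yes, and otherwise increment $x$. It has both properties.

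\medskip
\noindent{\it The ring.} Number the transitions $r=1,\dots,K$. We make the machine reversible by recording its history in an extra counter $h$, as in \cite{Be73}. A \emph{configuration} is a triple $(i,v,h)$, where $i$ is a state, $v\in\N^k$ and $h\in\N$. If transition $r$ takes $(i,v)$ to $(j,v')$, then the \emph{successor} of $(i,v,h)$ is $(j,v',Kh+r)$. The successor map is injective, and no configuration with $h=0$ is a successor.

Let $V$ be the $\F_2$-vector space whose basis consists of all pairs $(v,h)$ and all configurations. We define operators on $V$ as follows. Each of them vanishes on the basis vectors not mentioned.
\begin{itemize}
\item $a_l$ sends $(v,h)$ to $(v+\be_l,h)$, and $z_l$ fixes $(v,h)$ if $v_l=0$, for $1\leq l\leq k$.
\item $b_r$ sends $(v,h)$ to $(v,Kh+r)$, and $z_0$ fixes $(v,h)$ if $h=0$.
\item $q_i$ sends $(v,h)$ to $(i,v,h)$.
\item $c$ sends a configuration to its predecessor, if it has one.
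\end{itemize}
Let $R'$ be the ring generated by these operators. Each generator is a partial map of the basis, definable in Presburger arithmetic. A sum of monomials vanishes if and only if, for all basis vectors $\xi,\xi'$, an even number of the monomials send $\xi$ to $\xi'$. This is a Presburger sentence, so the word problem of $R'$ is decidable, uniformly in $e$.

Put $z=z_1\cdots z_k$ and $w=q_0zz_0$. Then $w\neq0$, and the following finitely many relations hold in $R'$.
\begin{enumerate}
\item[(R1)] For distinct $l,l'\geq1$, both $a_l$ and $z_l$ commute with $a_{l'}$, $z_{l'}$. Each $b_r$ commutes with $a_l$ and $z_l$, for $l\geq1$.
\item[(R2)] If transition $r$ goes from state $i$ to state $j$, then
\[q_i=cq_ja_lb_r,\qquad q_ia_l=cq_jb_r,\qquad\text{or}\qquad q_iz_l=cq_jb_rz_l,\]
according as $r$ increments $v_l$, decrements $v_l$, or is taken when $v_l=0$.
\item[(R3)] $cw=0$.
\end{enumerate}

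\medskip
\noindent{\it If $e$ halts, then $R'$ is residually finite.} For $m\geq1$, let $V_m\subset V$ be spanned by two kinds of basis vectors: the pairs $(v,h)\notin\{0,\dots,m\}^{k+1}$, and the configurations whose forward orbit, starting point included, has some coordinate of $(v,h)$ larger than $m$. Then $V_m$ has finite codimension and is invariant under all the generators. Since all forward orbits are finite, $\bigcap_mV_m=0$. So the finite rings $\operatorname{End}(V/V_m)$ separate the points of $R'$.

\medskip
\noindent{\it If $e$ does not halt, then $w=0$ in any finite ring with elements satisfying {\rm(R1)--(R3)}.} Write $a^v=\prod_la_l^{v_l}$. Suppose that transition $r$ takes $(i,v)$ to $(j,v')$. Then (R1) and (R2) give
\[q_i\,a^v\,z\,b\,z_0=c\,q_j\,a^{v'}\,z\,b_rb\,z_0\]
for every element $b$. In the third case of (R2) this uses $v_l=0$, which allows $z_l$ to be moved past $a^v$. Following the infinite run, we see that $w$ is a right multiple of $c^t$ for every $t$. In a finite ring, $c^{t}=c^{t+p}$ for some $t,p\geq1$. Writing $w=c^tx$, we get $w=c^pw=0$ by (R3).

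\medskip
Finally, list the generators of $R'$ as $y_1,\dots,y_d$, and let $I_e$ be the kernel of the surjection $\cF\to M_d(R')$ described above. Obtain $\Phi_e$ and $w_e$ from (R1)--(R3) and $w$ by substituting $\tilde y_l$ for $y_l$. All the required properties follow. \epf

\subsection{The diagonal argument}\mbox{}

\medskip
\noindent{\bf Proof of Theorem \ref{independent}.} Any computable sequence of machines $(e_i)_{i\in\N}$ gives rings $R_i=\cF/I_{e_i}$ and tests $\ft_i=\ft(\Phi_{e_i},w_{e_i})$. Whether or not the machines halt, the tests are computable from $i$, and the groups $\Lambda_{\N\setminus\{i\}}$ have uniformly solvable word problem. By Lemma \ref{tests}, we can therefore run a search, in parallel over all $i$, which returns the first $i$ for which it finds that $L(\Lambda_{\N\setminus\{i\}})$ passes $\ft_i$. If there is no such $i$, the search runs forever. A program for this search is computable from a program for the sequence $(e_i)$.

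By Kleene's recursion theorem, there is a computable sequence $(e_i)$ with the following property. For every $j$, the machine $e_j$ runs the search associated with this very sequence, and it halts if and only if the search returns an index different from $j$. We use this sequence.

By Theorem \ref{detect}(1), $L(\EL_\ell(R_i))$ passes $\ft_i$ for every $i$. It remains to show that the search returns nothing. Suppose that it returns $i$. Then $e_i$ does not halt, while $e_j$ halts for every $j\neq i$. By Proposition \ref{machines}(1), the rings $R_j$, $j\neq i$, are residually finite, and hence so is $B_{\N\setminus\{i\}}$. Thus $\Lambda_{\N\setminus\{i\}}$ is an increasing union of residually finite groups, and $L(\Lambda_{\N\setminus\{i\}})$ embeds into a matrix ultraproduct.

Since $L(\Lambda_{\N\setminus\{i\}})$ passes $\ft_i$, Lemma \ref{tests} shows that some matrix algebra passes $\ft_i$. By Theorem \ref{detect}(2), $\cF$ has a finite quotient in which $\Phi_{e_i}$ vanishes and $w_{e_i}$ does not. As $e_i$ does not halt, this contradicts Proposition \ref{machines}(2). \epf

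\end{document}
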